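\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\title{Optimal convergence rates in quasi-periodic homogenization of viscous Hamilton--Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

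\begin{document}
\maketitle

\begin{abstract}
We determine the rate of homogenization for uniformly parabolic Hamilton--Jacobi equations in which both the diffusion matrix and the uniformly convex Hamiltonian are smooth and quasi-periodic. If the frequencies have Diophantine exponent $\nu$, the error is $O(\eps^{2/(\nu+2)})$ for all Lipschitz initial data and in every dimension. For almost every choice of $N>d$ frequencies in $\R^d$, this gives every exponent below $2d/(N+d)$. A smooth potential made of sparse wells shows that the exponent is optimal. It also shows that bounded correctors need not exist, in contrast with the linear elliptic theory. The upper bound rests on a one-sided estimate for second-order differences of solutions under translations of the coefficients. As an application we obtain large deviation asymptotics, with the optimal error exponent, for heat kernels of quasi-periodic operators.
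\end{abstract}

\section{Introduction}

Let $M$ be a real $N\times d$ matrix and let $\theta\in\T^N=\R^N/\Z^N$. We study, as $\eps\to0$, the viscous Hamilton--Jacobi equation with quasi-periodic coefficients
\begin{equation}\label{eq}
\begin{cases}
\partial_tu_\eps-\eps A(\theta+Mx/\eps):D^2u_\eps+H(\theta+Mx/\eps,Du_\eps)=0&\text{in }\R^d\times(0,\infty),\\
u_\eps(\cdot,0)=g&\text{on }\R^d,
\end{cases}
\end{equation}
where $g$ is Lipschitz and $A:X=\tr(AX)$. We call $\theta$ the phase. The symmetric matrix $A$ is smooth on $\T^N$ and the Hamiltonian $H$ is smooth on $\T^N\times\R^d$. For some $\mu>0$ they satisfy
\begin{equation}\label{cond}
\mu I\le A\le\mu^{-1}I,\qquad \mu I\le D_p^2H\le\mu^{-1}I,\qquad |D_\theta H|\le\mu^{-1}(1+|p|^2).
\end{equation}
On the frequencies we impose the Diophantine condition
\begin{equation}\label{dio}
|M^Tk|\ge c_M|k|^{-\nu}\quad\text{for all }k\in\Z^N\setminus\{0\},
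\end{equation}
with $c_M,\nu>0$. If $N>d$, then necessarily $\nu\ge(N-d)/d$, and almost every $M$ satisfies \eqref{dio} for each $\nu>(N-d)/d$.

Write $S_t^\theta g$ for the solution of \eqref{eq} with $\eps=1$ at time $t$. By the qualitative theory \cite{LS05}, $u_\eps$ converges to the viscosity solution of
\begin{equation}\label{hom}
\partial_tu_0+\Hb(Du_0)=0,\quad u_0(\cdot,0)=g,\qquad\text{where}\quad \Hb(p)=-\lim_{t\to\infty}\frac1t\,S^\theta_t(p\cdot x)(0).
\end{equation}
The question addressed here is how fast this convergence is.

In periodic media the question has been studied extensively. The rate $O(\eps^{1/3})$ is due to Capuzzo-Dolcetta and Ishii \cite{CDI} for first-order equations; see \cite{CCM} for equations with viscosity. For convex first-order equations, Tran and Yu \cite{TY} reached the optimal rate $O(\eps)$ by means of Burago's curve cutting lemma \cite{Bu}. In the viscous case, Qian, Sprekeler, Tran and Yu \cite{QSTY} proved that the optimal rate for general Hamiltonians is $O(\eps^{1/2})$. Liu, Tran and Yu \cite{LTY} recently obtained the sharp rate $O(\eps|\log\eps|)$ for quadratic Hamiltonians.

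Much less is known without periodicity. Almost-periodic Hamilton--Jacobi equations were homogenized by Ishii \cite{Is} and by Lions and Souganidis \cite{LS05}, and first-order equations may have no correctors \cite{LS03}. For first-order equations, Armstrong, Cardaliaguet and Souganidis \cite{ACS} gave a rate in terms of a modulus of almost periodicity. Hu, Tu and Zhang \cite{HTZ} found algebraic rates for one-dimensional mechanical Hamiltonians; see also \cite{TZZ}. The error estimates of Armstrong and Cardaliaguet \cite{AC} for viscous equations require a finite range of dependence, which excludes quasi-periodic media. To our knowledge no algebraic rate has been published for \eqref{eq} with $N>d$, even for $d=1$ and $A=1$. The situation is quite different for linear elliptic equations in divergence form. There, smooth coefficients with Diophantine frequencies admit bounded correctors, and the periodic rate $O(\eps)$ persists \cite{Ko,AGK,SZ,XN}. Since \eqref{eq} is uniformly parabolic, one might expect it to retain its periodic rate as well. We show that it does not.

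Our starting point is the method of Armstrong, Gloria and Kuusi \cite{AGK} and of Shen and Zhuge \cite{SZ}, as developed for higher-order systems by Xu and Niu \cite{XN}. One estimates \emph{higher-order} differences of approximate correctors under translations of the coefficients. A quantitative ergodic theorem then converts these estimates into a bound on the correctors themselves. In the linear theory the differences are controlled by large-scale H\"older estimates. These are not available for \eqref{eq}, whose linearization contains a drift of order one. We show that second-order differences can nevertheless be bounded from one side, and that one side is enough. To state the result, let
\begin{equation}\label{rho}
\rho(R)=\max_{\theta\in\R^N}\ \min_{|z|\le R}\ \dist(\theta+Mz,\Z^N).
\end{equation}

\begin{theorem}\label{thm1}
Assume \eqref{cond}, and let $g$ be Lipschitz with constant $P$. Then for all $x\in\R^d$, $t\ge0$ and $R\ge1$,
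\begin{equation}\label{osc}
\osc_{\theta\in\T^N}S_t^\theta g(x)\le C\big\{R+t\rho(R)^2\big\},
\end{equation}
where $C$ depends only on $A,H,M$ and $P$. If \eqref{dio} holds, the left-hand side is at most $C(1+t)^{\nu/(\nu+2)}$.
\end{theorem}

For $g=p\cdot x$, the function $\theta\mapsto S_T^\theta g(0)$ plays the role of the approximate corrector at scale $T$. First-order differences would give \eqref{osc} with $\rho(R)$ in place of $\rho(R)^2$. The next theorem turns \eqref{osc} into a convergence rate with no loss in the exponent, and the one after it shows that this rate cannot be improved.

\begin{theorem}\label{thm2}
Assume \eqref{cond} and \eqref{dio}, and let $g$ be Lipschitz with constant $P$. Then for all $\eps>0$, $\theta\in\T^N$, $x\in\R^d$ and $t\ge0$,
\begin{equation}\label{rate}
|u_\eps(x,t)-u_0(x,t)|\le C\,\eps^{\frac{2}{\nu+2}}(\eps+t)^{\frac{\nu}{\nu+2}},
\end{equation}
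where $C$ depends only on $A,H,M,\nu$ and $P$.
\end{theorem}

\begin{theorem}\label{thm3}
Let $N>d$. Suppose that $M$ is injective, satisfies \eqref{dio}, and for some $c_M',\nu'>0$ satisfies
\begin{equation}\label{dio2}
\dist(k,M\R^d)\ge c_M'|k|^{-\nu'}\quad\text{for all }k\in\Z^N\setminus\{0\}.
\end{equation}
Then there is $\cV\in C^\infty(\T^N)$ such that the following hold for $A=I$, $H=|p|^2+\cV(\theta)$, $g=0$ and every phase.
\begin{enumerate}
\item[(i)] For all small $\eps$,
\begin{equation}\label{lower}
\|u_\eps-u_0\|_{L^\infty(\R^d\times[0,1])}\ge c\inf_{R\ge1}\big\{\eps R+\rho(R)^2\big\}\ge c'\eps^{\frac{2d}{N+d}}.
\end{equation}
\item[(ii)] If $M$ does not satisfy \eqref{dio} with an exponent $\nu_1>0$, then the left-hand side of \eqref{lower} is at least $c\,\eps^{2/(\nu_1+2)}$ along a sequence $\eps\to0$.
\item[(iii)] The cell problem $-\Delta\chi+|D\chi|^2+\cV(\theta+Mx)=\mathrm{const}$ has no bounded solution in $\R^d$.
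\end{enumerate}
\end{theorem}

Thus, for each $M$ as in Theorem \ref{thm3}, the optimal exponent is $2/(\nu(M)+2)$, where $\nu(M)$ is the infimum of the exponents allowed in \eqref{dio}. Almost every $M$ qualifies, with optimal exponent $2d/(N+d)$. For the algebraic frequencies of Remark \ref{rem:alg}, the bounds \eqref{rate} and \eqref{lower} agree up to a constant. For instance, the optimal rate for the frequencies $1$ and $\sqrt2$ on the line is exactly $\eps^{2/3}$. In particular, differences of order three or more bring no further gain, even for $C^\infty$ coefficients. Our potential is not analytic, and we make no claim about degenerate diffusions or Hamiltonians that are not uniformly convex.

The Hopf--Cole transformation gives the following consequence for linear equations.

\begin{theorem}\label{thm4}
Let $A$ be as in \eqref{cond}, let $b$ and $c$ be smooth on $\T^N$, and assume \eqref{dio}. Let $\Gamma(t,x,y)$ be the fundamental solution of $\partial_t-A:D^2-b\cdot D-c$, with coefficients evaluated at $\theta+Mx$. Let $\Lb$ be the Legendre transform of the effective Hamiltonian of $H=Ap\cdot p-b\cdot p+c$. Then for every $K>0$,
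\begin{equation}\label{heat}
\Big|\log\Gamma(t,x,y)+t\Lb\Big(\frac{x-y}{t}\Big)\Big|\le C_K\,t^{\frac{\nu}{\nu+2}}\qquad\text{for }t\ge1,\ |x-y|\le Kt.
\end{equation}
\end{theorem}

The exponent in \eqref{heat} is optimal as well; see Remark \ref{rem:heat}.

We now describe the organization of the paper and the origin of the arguments. Section \ref{sec:pre} collects facts on $\rho$ and on the operators $S_t^\theta$. Theorem \ref{thm1} is proved in Section \ref{sec:erg}. Differentiating the equation twice in the phase produces a term that comes from the variation of $A$ and is not controlled by the convexity of $H$. We absorb it by adding a Bernstein-type correction.

Section \ref{sec:cone} deals with solutions whose initial datum is a cone. A viscous equation has no minimizing curves to which Burago's lemma could be applied. We construct substitutes from the fact that $S_t^\theta$ commutes with minima up to a logarithmic error. This fact is an inequality version of the Hopf--Cole superposition principle. Approximate superadditivity with logarithmic losses is familiar from \cite{Al,AC}, and the cutting step follows \cite{Bu,TY}. Theorems \ref{thm2} and \ref{thm4} are deduced in Section \ref{sec:rate}.

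In Section \ref{sec:msa} we construct $\cV$ and analyze the operator $\Delta+\cV$ near the top of its spectrum. The induction on scales, and the use of an even potential with a nondegenerate extremum, are modeled on the localization proofs of Fr\"ohlich--Spencer \cite{FS}, Sinai \cite{Si} and Fr\"ohlich--Spencer--Wittwer \cite{FSW}. At the edge of the spectrum the maximum principle is available, which allows a short self-contained argument in all dimensions. Theorem \ref{thm3} is proved in Section \ref{sec:opt}.

The letters $C$ and $c$ stand for positive constants that may change between occurrences and are independent of $\eps$, $t$, $x$ and $\theta$. We write $B(x,r)$ for the open ball, $B_r=B(0,r)$, and $D$ for the gradient in $x$.

\section{Quasi-periodic coefficients and the solution operator}\label{sec:pre}

\subsection{Diophantine frequencies}

The function $\rho$ is continuous and nonincreasing. Part (i) of the next lemma is a standard estimate; see \cite{BGW} for $d=1$.

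\begin{lemma}\label{lem:rho}
\begin{enumerate}
\item[(i)] If \eqref{dio} holds, then $\rho(R)\le CR^{-1/\nu}$ for $R\ge1$.
\item[(ii)] If $N>d$, then $\rho(R)\ge cR^{-d/(N-d)}$ for $R\ge1$.
\item[(iii)] If $k\in\Z^N$ and $M^Tk\neq0$, then $\rho\big(1/(4|M^Tk|)\big)\ge1/(4|k|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta$ and $\psi$ be smooth probability densities supported in the unit balls of $\R^N$ and $\R^d$. For $0<\delta<1/2$, let $f$ be the periodization of $\delta^{-N}\zeta(\cdot/\delta)$. Then
\[
\Big|\int f(\theta+RMz)\psi(z)\,dz-1\Big|\le\sum_{k\ne0}|\widehat\zeta(\delta k)|\,|\widehat\psi(RM^Tk)|.
\]
By \eqref{dio}, the points $M^Tk$ with $|k|\le Q$ are $cQ^{-\nu}$-separated in $\R^d$. Since $|\widehat\psi(\xi)|\le C|\xi|^{-d-1}$, it follows that
\[
\sum_{0<|k|\le Q}|\widehat\psi(RM^Tk)|\le C(Q^\nu/R)^{d+1}.
\]
Take $Q=2^j/\delta$, $j\ge0$, and use the rapid decay of $\widehat\zeta$. The full sum is then at most $C(\delta^{-\nu}/R)^{d+1}$. If $R\ge C\delta^{-\nu}$, the integral is therefore positive for every $\theta$, and so $\rho(R)\le\delta$. This proves (i).

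The closed $\rho(R)$-neighborhood of $\{Mz:|z|\le R\}$ projects onto $\T^N$ and has measure at most $CR^d\rho(R)^{N-d}$. This gives (ii). For (iii), choose $\theta$ with $k\cdot\theta=1/2$. Then $|k\cdot(\theta+Mz-j)|\ge1/4$ for all $j\in\Z^N$ and $|z|\le1/(4|M^Tk|)$.
\end{proof}

\begin{remark}\label{rem:alg}
By the Borel--Cantelli lemma, almost every $M$ satisfies \eqref{dio2} for some $\nu'$, and \eqref{dio} for all $\nu>(N-d)/d$. The endpoint is attained as follows. Take a totally real number field of degree $N$, with integral basis $(\omega_i)$ and embeddings $(\varsigma_j)$, and put $M_{ij}=\varsigma_j(\omega_i)$ for $j\le d$. The norm of $\sum k_i\omega_i$ is a nonzero integer, so $|M^Tk|^d|k|^{N-d}\ge c$. Let $(\omega_i^*)$ be the dual basis for the trace form. The vectors $(\varsigma_j(\omega_i^*))_i$ with $j>d$ are orthogonal to $M\R^d$, and the norm of $\sum k_i\omega_i^*$ is bounded away from zero. Hence $\dist(k,M\R^d)^{N-d}|k|^d\ge c$.
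\end{remark}

\subsection{The solution operator}

Let $\cG$ be the set of smooth functions on $\R^d$ all of whose derivatives of positive order are bounded. For a solution $u$ of \eqref{eq} with $\eps=1$, we denote the linearized operator by
\[
\cL=\partial_t-A:D^2+\beta\cdot D,\qquad \beta=D_pH(\theta+Mx,Du).
\]

\begin{lemma}\label{lem:apriori}
Assume \eqref{cond} and let $g\in\cG$. Then \eqref{eq} with $\eps=1$ has a global solution $u$ that is smooth in $(x,t,\theta)$, and whose derivatives of positive order are bounded on bounded time intervals. Moreover,
\begin{equation}\label{apriori}
|\partial_tu|+|Du|+|D^2u|+|D^3u|\le C\quad\text{in }\R^d\times[0,\infty),
\end{equation}
where $C$ depends only on $A,H,M$ and $\|Dg\|_{C^3}$.
\end{lemma}

\begin{proof}
The equation is semilinear. By the classical theory \cite{LSU}, a smooth solution exists locally in time and continues as long as $Du$ stays bounded. Since $\cL\partial_tu=0$, the maximum principle bounds $\partial_tu$ by its initial values. Differentiating the equation in $x$ and using \eqref{cond}, we find
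\[
\cL|Du|^2\le-2\mu|D^2u|^2+C|Du||D^2u|+C|Du|(1+|Du|^2).
\]
The equation also gives $|D^2u|\ge c|\partial_tu+H|\ge c|Du|^2-C$. Hence $\cL|Du|^2\le-c|Du|^4+C$, and $Du$ is bounded uniformly in time.

The oscillation of $u$ on unit cylinders is now bounded, so the local $L^p$ and Schauder estimates give \eqref{apriori}. Difference quotients in $\theta$ solve linear equations with smooth bounded coefficients and zero initial data. This yields the smoothness in $\theta$.
\end{proof}

Smooth sub- and supersolutions with bounded derivatives can be compared by the linear maximum principle. Thus $S_t^\theta$ is an order preserving semigroup on $\cG$ that commutes with the addition of constants. In particular it is a contraction in the uniform distance. It extends, with the same properties, to all uniformly continuous functions, and this extension is what we mean by the solution of \eqref{eq}. By uniqueness,
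\begin{equation}\label{cov}
S_t^\theta[g(\cdot-z)](x+z)=S_t^{\theta+Mz}g(x).
\end{equation}
If $g$ is Lipschitz with constant $Q$, its mollification at scale one differs from $g$ by at most $Q$, and each derivative of the mollification is bounded in terms of $Q$. Therefore \eqref{apriori} implies
\begin{equation}\label{lip}
|S_t^\theta g(x)-S_s^\theta g(y)|\le C_Q(1+|x-y|+|t-s|).
\end{equation}

\section{Second-order differences and a quantitative ergodic theorem}\label{sec:erg}

The following elementary lemma replaces the ergodic theorems of \cite{AGK,SZ,XN}. It needs only an upper bound on second-order differences.

\begin{lemma}\label{lem:erg}
Let $F\in C^2(\T^N)$. Suppose that $D_\theta^2F\le C_2I$, and that $|F(\theta+Mz)-F(\theta)|\le C_1|z|$ for all $\theta$ and $z$. Then $\osc F\le C_1R+\frac12C_2\rho(R)^2$ for every $R>0$.
\end{lemma}

\begin{proof}
Let $F$ attain its minimum at $\theta_0$. Its gradient vanishes there, so
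\[
F(\theta)\le F(\theta_0)+\tfrac12C_2\dist(\theta-\theta_0,\Z^N)^2.
\]
Given $\theta$, choose $|z|\le R$ with $\dist(\theta+Mz-\theta_0,\Z^N)\le\rho(R)$, and apply this inequality at $\theta+Mz$.
\end{proof}

\begin{lemma}\label{lem:second}
In the setting of Lemma \ref{lem:apriori}, $D_\theta^2u(x,t)\le CtI$, where $C$ depends only on $A,H,M$ and $\|Dg\|_{C^3}$.
\end{lemma}

\begin{proof}
Fix a unit vector in $\R^N$, and let a prime denote the derivative in $\theta$ in that direction. Put $v=u'$ and $w=u''$. Both vanish at $t=0$. Differentiating the equation, we obtain
\begin{align*}
\cL v&=A':D^2u-H'=:f,\\
\cL w&=-D_p^2H\,Dv\cdot Dv+2A':D^2v-2D_pH'\cdot Dv+A'':D^2u-H''.
\end{align*}
By \eqref{cond} and \eqref{apriori},
\begin{equation}\label{Lw}
\cL w\le-\mu|Dv|^2+C\big(1+|Dv|+|D^2v|\big).
\end{equation}
To control $D^2v$ we differentiate the equation for $v$ in $x_k$:
\[
\cL\partial_kv=\partial_kf+\partial_kA:D^2v-\partial_k\beta\cdot Dv.
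\]
Since $Df$ and $D\beta$ are bounded by \eqref{apriori}, this gives
\begin{equation}\label{LDv}
\cL|Dv|^2\le-2\mu|D^2v|^2+C|Dv|\big(1+|Dv|+|D^2v|\big)\le-\mu|D^2v|^2+C_*\big(1+|Dv|^2\big).
\end{equation}
Set $W=w+\frac{\mu}{2C_*}|Dv|^2$. By \eqref{Lw} and \eqref{LDv},
\[
\cL W\le-\frac\mu2|Dv|^2-\frac{\mu^2}{2C_*}|D^2v|^2+C\big(1+|Dv|+|D^2v|\big)\le C.
\]
The function $W$ vanishes at $t=0$ and is bounded on bounded time intervals. The maximum principle yields $w\le W\le Ct$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Mollifying $g$ at scale one changes $S_t^\theta g$ by at most $P$. We may therefore assume that $g\in\cG$ and that $\|Dg\|_{C^3}$ is bounded in terms of $P$. Let $F(\theta)=S_t^\theta g(x)$. By \eqref{cov}, the contraction property and \eqref{apriori},
\[
|F(\theta+Mz)-F(\theta)|=\big|S_t^\theta[g(\cdot-z)](x+z)-S_t^\theta g(x)\big|\le C|z|.
\]
Lemmas \ref{lem:erg} and \ref{lem:second} now give \eqref{osc}. For the last assertion, use Lemma \ref{lem:rho}(i) and take $R=(1+t)^{\nu/(\nu+2)}$.
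\end{proof}

\section{Estimates of solutions with conical data}\label{sec:cone}

In this section we assume \eqref{cond} and \eqref{dio}, and we fix $P\ge1$. Constants may depend on $P$. Set
\[
a=\frac{\nu}{\nu+2}\in(0,1),\qquad e(t)=(1+t)^a,\qquad\varphi_y(x)=P|x-y|,\qquad m(t,x)=S_t^0\varphi_0(x).
\]
By \eqref{cov}, Theorem \ref{thm1} and \eqref{lip}, for all $\theta,t,x,y$,
\begin{gather}
|S_t^\theta\varphi_y(x)-m(t,x-y)|\le Ce(t),\label{trans}\\
\big|m(t,x)-P|x|\big|\le C(1+t).\label{crude}
\end{gather}
Our goal is to show that $m$ is within $Ce(t)$ of a convex, positively homogeneous function of $(t,x)$.

\begin{lemma}\label{lem:sub}
For $t,t_i\ge0$ and $x,z,x_i\in\R^d$,
\begin{gather}
m(t,x+z)\le m(t,x)+P|z|+Ce(t),\label{Plip}\\
m\Big(\sum_{i=1}^kt_i,\sum_{i=1}^kx_i\Big)\le\sum_{i=1}^k\big\{m(t_i,x_i)+Ce(t_i)\big\},\label{subadd}
\end{gather}
where $C$ does not depend on $k$.
\end{lemma}

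\begin{proof}
Apply $S_t^0$ to the inequality $\varphi_0\le\varphi_z+P|z|$, evaluate at $x+z$, and use \eqref{trans}. This gives \eqref{Plip}. Combining \eqref{trans} with \eqref{Plip}, we obtain
\[
S_t^0\varphi_y\le\varphi_{y+x}+m(t,x)+Ce(t)\quad\text{in }\R^d
\]
for all $x$ and $y$. Iterate this inequality with $(t,x)=(t_i,x_i)$, starting from $\varphi_0$, and evaluate the result at $\sum x_i$.
\end{proof}

Inequalities in the opposite direction come from the next lemma.

\begin{lemma}\label{lem:min}
If $f_1,\dots,f_k$ are uniformly continuous, then
\[
S_t^\theta\big(\min_if_i\big)\ge\min_iS_t^\theta f_i-2\mu^{-2}\log k.
\]
\end{lemma}

\begin{proof}
By uniform approximation we may assume that $f_i\in\cG$. Let $u_i=S_t^\theta f_i$ and $\lambda=\mu^2/2$, and define
\[
W=-\frac1\lambda\log\sum_ie^{-\lambda u_i},\qquad\pi_i=e^{\lambda(W-u_i)},\qquad\Sigma=\sum_i\pi_i(Du_i-DW)\otimes(Du_i-DW).
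\]
Then $\sum\pi_i=1$, and
\[
\partial_tW=\sum_i\pi_i\partial_tu_i,\qquad DW=\sum_i\pi_iDu_i,\qquad D^2W=\sum_i\pi_iD^2u_i-\lambda\Sigma.
\]
Using the equations for the $u_i$ and then \eqref{cond}, we get
\[
\partial_tW-A:D^2W+H(\cdot,DW)=\lambda A:\Sigma+H(\cdot,DW)-\sum_i\pi_iH(\cdot,Du_i)\le\Big(\frac\lambda\mu-\frac\mu2\Big)\tr\Sigma=0.
\]
Thus $W$ is a subsolution with bounded derivatives. Since $\min u_i-\lambda^{-1}\log k\le W\le\min u_i$, the lemma follows by comparison.
\end{proof}

\begin{lemma}\label{lem:HL}
Let $f$ be uniformly continuous, with $|f(x)-f(y)|\le Q(1+|x-y|)$ for all $x,y$. Then for all $\theta,t,x$ there is $y\in\R^d$ such that
\[
S_t^\theta f(x)\ge f(y)+m(t,x-y)-C_Qe(t).
\]
\end{lemma}

\begin{proof}
Let $R=K(1+t)$, where $K$ is large, and let $Y=\Z^d\cap B(x,R+\sqrt d)$. Define
\[
f_y=f(y)+\varphi_y-Q(1+\sqrt d)-P\sqrt d\quad(y\in Y),\qquad f_*=f(x)-Q+R-(Q+1)|\cdot-x|.
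\]
At a point of $B(x,R)$ we have $f\ge f_y$, where $y$ is a nearest lattice point. Outside $B(x,R)$ we have $f\ge f_*$. Lemma \ref{lem:min} therefore gives
\[
S_t^\theta f(x)\ge\min\Big\{S_t^\theta f_*(x),\ \min_{y\in Y}S_t^\theta f_y(x)\Big\}-C\log(1+\#Y).
\]
Let $y_0$ be a lattice point nearest to $x$. By \eqref{lip},
\[
S_t^\theta f_*(x)\ge f(x)+R-C_Q(1+t),\qquad S_t^\theta f_{y_0}(x)\le f(x)+C_Q(1+t),
\]
with $C_Q$ independent of $K$. So $f_*$ can be dropped from the minimum if $K=2C_Q$. It remains to use \eqref{trans} and the bound $\log(1+\#Y)\le C_Qe(t)$.
\end{proof}

By \eqref{lip}, Lemma \ref{lem:HL} applies to $f=m(t,\cdot)$ with $Q$ independent of $t$. Hence for every $t$ and $X$ there are $X',X''$ such that
\begin{equation}\label{mid}
X'+X''=X,\qquad m(t,X')+m(t,X'')\le m(2t,X)+Ce(t).
\end{equation}
We next show that one may take $X'=X''$. For this we use the Hobby--Rice theorem \cite{HR}: given $q$ integrable functions on an interval, there is a union of at most $q+1$ subintervals that carries exactly half of the integral of each function.

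\begin{lemma}\label{lem:half}
For all $T\ge0$ and $X\in\R^d$, we have $2m(T/2,X/2)\le m(T,X)+Ce(T)$.
\end{lemma}

\begin{proof}
For $T\le2$ this follows from \eqref{crude}. Let $T>2$, and choose an integer $n$ such that $h=2^{-n}T\in[1,2)$. Consider the dyadic subintervals of $[0,T]$ of length at least $h$, and call those of length $h$ elementary. To each dyadic interval $I$ we attach a displacement $X_I\in\R^d$ and a cost $c_I\in\R$, and we write $m_I=m(|I|,X_I)$.

For $I=[0,T]$ let $X_I=X$ and $c_I=m_I$. Suppose that $X_I$ and $c_I$ are defined, and let $I',I''$ be the halves of $I$. Choose $X_{I'}$ and $X_{I''}$ by \eqref{mid}, so that their sum is $X_I$. Then define $c_{I'}$ and $c_{I''}$ by
\[
c_{I'}+c_{I''}=c_I,\qquad m_{I'}-c_{I'}=m_{I''}-c_{I''}.
\]
It follows that $m_{I'}-c_{I'}\le\frac12(m_I-c_I)+Ce(|I|)$. Since $e(2^js)\le2^{ja}e(s)$ and $a<1$, iteration gives
\begin{equation}\label{defect}
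m_I\le c_I+C\sum_{j\ge1}2^{-j}e(2^j|I|)\le c_I+Ce(|I|).
\end{equation}

Let $\xi$ and $\omega$ be the step functions equal to $X_I/h$ and $c_I/h$ on each elementary interval $I$. For any interval $J\subset[0,T]$, put $X_J=\int_J\xi$ and $c_J=\int_J\omega$. For dyadic $J$ this agrees with the previous definition. If $J$ lies in an elementary interval $I$ and $s=|J|/h$, then \eqref{crude} and \eqref{defect} yield
\begin{equation}\label{partial}
m(|J|,X_J)\le sP|X_I|+C\le s\,m_I+C\le c_J+C.
\end{equation}

Apply the Hobby--Rice theorem to $1$, $\omega$ and the components of $\xi$. We obtain at most $d+3$ disjoint intervals with total length $T/2$, total displacement $X/2$ and total cost $m(T,X)/2$. Each of them splits into at most two parts of elementary intervals and a family of dyadic intervals containing at most two of each length. We apply \eqref{subadd} to all these pieces, and use \eqref{defect} and \eqref{partial}:
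\[
m(T/2,X/2)\le\frac12m(T,X)+C\sum_{j=0}^ne(2^jh)\le\frac12m(T,X)+Ce(T).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:LP}
There is a convex function $L_P$ on $\R^d$, Lipschitz with constant $P$, such that
\[
|m(t,x)-tL_P(x/t)|\le Ce(t)\quad\text{for all }t>0,\ x\in\R^d.
\]
\end{prop}

\begin{proof}
By \eqref{subadd} and Lemma \ref{lem:half}, $|m(2t,2x)-2m(t,x)|\le Ce(t)$. Hence the limit
\[
\overline m(t,x)=\lim_{j\to\infty}2^{-j}m(2^jt,2^jx)
\]
exists, and $|\overline m-m|\le C\sum_j2^{-j}e(2^jt)\le Ce(t)$. The function $\overline m$ is Lipschitz by \eqref{lip} and subadditive by \eqref{subadd}, and $\overline m(2t,2x)=2\overline m(t,x)$. It is therefore midpoint convex, hence convex, and $\overline m(0,0)=0$. The quotient $\overline m(st,sx)/s$ is then nondecreasing in $s$ and invariant under $s\mapsto2s$, so it is constant. We take $L_P=\overline m(1,\cdot)$, whose Lipschitz constant is at most $P$ by \eqref{Plip}.
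\end{proof}

\section{Convergence rates}\label{sec:rate}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $P\ge1$. Since $g\le g(y)+\varphi_y$, estimate \eqref{trans} gives $S_t^\theta g(x)\le g(y)+m(t,x-y)+Ce(t)$ for every $y$. Together with Lemma \ref{lem:HL} and Proposition \ref{prop:LP}, this shows that
\begin{equation}\label{HLP}
\Big|S_t^\theta g(x)-\inf_y\Big\{g(y)+tL_P\Big(\frac{x-y}{t}\Big)\Big\}\Big|\le Ce(t).
\end{equation}

We now identify the infimum. Take $g=p\cdot x$ with $|p|\le P$. Then \eqref{HLP} shows that the limit in \eqref{hom} exists and equals the Legendre transform $L_P^*(p)$. As $P$ is arbitrary, $\Hb$ is finite and convex on $\R^d$. Comparison with affine functions gives $\Hb(p)\ge\min_\theta H(\theta,p)$, so $\Lb=\Hb^*$ is finite.

Since $L_P$ is $P$-Lipschitz, $L_P^*=+\infty$ for $|p|>P$. Thus $L_P$ and the infimal convolution of $\Lb$ with $P|\cdot|$ are finite convex functions with the same Legendre transform, and they coincide. A $P$-Lipschitz function $g$ is unchanged by infimal convolution with $P|\cdot|$. We may therefore replace $L_P$ by $\Lb$ in \eqref{HLP}. The infimum is then the Hopf--Lax formula for the solution of \eqref{hom}.

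Finally, $u_\eps(x,t)=\eps S^\theta_{t/\eps}g_\eps(x/\eps)$, where $g_\eps=\eps^{-1}g(\eps\,\cdot)$ is again $P$-Lipschitz. The Hopf--Lax formula is invariant under this scaling. Hence $|u_\eps-u_0|\le C\eps\,e(t/\eps)$, which is \eqref{rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
The Hamiltonian satisfies \eqref{cond} after $\mu$ is decreased, and the Hopf--Cole transformation gives
\[
e^{-S_t^\theta g(x)}=\int\Gamma(t,x,z)e^{-g(z)}\,dz.
\]
We use Aronson's two-sided Gaussian bounds on bounded time intervals \cite{Ar}. They imply \eqref{heat} for bounded $t$. They also imply $\Gamma(1,z,y)\le C_Pe^{-P|z-y|}$ for each $P$ and, by chaining, $\Gamma(s,z,y)\ge e^{-Cs}$ for $s\ge1$ and $|z-y|\le s$.

Let $t$ be large and $|x-y|\le Kt$. The function $\Phi(\tau)=\tau\Lb((x-y)/\tau)$ is Lipschitz on $[t/2,t]$, with a constant independent of $t,x,y$. Let $P$ exceed the Lipschitz constant of $\Lb$ on $B_{2K+1}$. For $Q\in\{P,P+1\}$ and $\tau\in[t/2,t]$, the Hopf--Lax infimum at $(x,\tau)$ for the datum $Q|\cdot-y|$ is attained at $y$, by convexity. Theorem \ref{thm2} therefore gives
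\[
Z_Q(\tau):=\int\Gamma(\tau,x,z)e^{-Q|z-y|}\,dz=\exp\big(-\Phi(\tau)+O(t^a)\big).
\]
The semigroup property yields $\Gamma(t,x,y)\le CZ_P(t-1)$, which is the required upper bound.

For the lower bound let $s=C_1t^a$, where $C_1$ is a large constant and $t$ is so large that $s\le t/2$. The region $|z-y|>s$ contributes at most $e^{-s}Z_P(t-s)\le\frac12Z_{P+1}(t-s)$ to $Z_{P+1}(t-s)$. Consequently
\[
\Gamma(t,x,y)\ge e^{-Cs}\int_{|z-y|\le s}\Gamma(t-s,x,z)\,dz\ge\frac12e^{-Cs}Z_{P+1}(t-s),
\]
and \eqref{heat} follows.
\end{proof}

\section{Multiscale estimates at the edge of the spectrum}\label{sec:msa}

From now on $M$ is as in Theorem \ref{thm3}, and $\Pi$ denotes the orthogonal complement of $M\R^d$ in $\R^N$. For a bounded potential $V$ and a ball $B$, let $\lambda(V,B)$ be the largest Dirichlet eigenvalue of $\Delta+V$ in $B$.

\subsection{Construction of the potential}

Fix an even function $0\le U\in C_c^\infty(B_1)$ such that the top of the spectrum of $\Delta+U$ in $L^2(\R^d)$ equals $5$. This is achieved by adjusting the amplitude of $U$. Fix also an even smooth function $\alpha$ on $\Pi$, compactly supported in the open unit ball, such that
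\[
\alpha(0)=1,\qquad0\le\alpha(\sigma)\le1-|\sigma|^2\quad\text{for }|\sigma|\le1.
\]
Put $c_0=1/(4\|U\|_\infty+4)$ and $q=3\nu'+4d$. For a large integer $\ell_0$, to be chosen, define the scales
\[
\ell_{j+1}=\ell_j^2,\qquad\delta_0=1,\qquad\delta_j=\ell_j^{-q}\quad(j\ge1).
\]
In this section, constants $C$ do not depend on $\ell_0$ or $j$.

Given $r\in(0,1)$, write each $k\in\Z^N$ as $k=Mx_k+rs_k$ with $x_k\in\R^d$ and $s_k\in\Pi$. If $k\ne0$ and $|s_k|\le2\delta\le2$, then \eqref{dio2} gives
\[
\|M\||x_k|+2\ge|k|\ge\big(c_M'/(2r\delta)\big)^{1/\nu'}.
\]
We choose $r$ so small, depending on $\ell_0$, that this forces $|x_k|\ge\ell_0^3\delta^{-1/\nu'}$. In particular, for every $j\ge0$,
\begin{equation}\label{sep}
k\ne0\ \text{ and }\ |s_k|\le2\delta_j\quad\Longrightarrow\quad|x_k|\ge\ell_j^3.
\end{equation}
Define
\begin{equation}\label{defV}
\cV(Mx+r\sigma)=V_\sigma(x):=\sum_{k\in\Z^N}\alpha(\sigma-s_k)\,U(x-x_k),\qquad x\in\R^d,\ \sigma\in\Pi.
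\end{equation}
The sum is locally finite, so $\cV$ is smooth and $\Z^N$-periodic. By \eqref{sep} with $j=0$, its nonzero terms have disjoint supports. Hence $0\le V_\sigma\le\|U\|_\infty$, and the derivatives of $V_\sigma$ in $\sigma$ are bounded independently of $\ell_0$. Moreover,
\[
V_\sigma(x_k+\cdot)=V_{\sigma-s_k},\qquad V_{-\sigma}(x)=V_\sigma(-x).
\]
Let $\Lambda$ be the top of the spectrum of $\Delta+V_0$ in $L^2(\R^d)$. Since $V_0\ge U$, we have $5\le\Lambda\le\|U\|_\infty$.

A potential $V$ is called \emph{admissible} if it is obtained from some $V_\sigma$ by keeping a subset of the terms in \eqref{defV}. If the $k$-th term is kept and $|\sigma-s_k|<\delta$, we call $x_k$ a \emph{$\delta$-well} of $V$. By \eqref{sep}, distinct $\delta_j$-wells are at least $\ell_j^3$ apart.

A \emph{$\delta$-subsolution} is a nonnegative Lipschitz function $\phi$ that satisfies, in the weak sense,
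\[
\Delta\phi+(V-\Lambda+c_0\delta^2)\phi\ge0.
\]
It is then a $\delta'$-subsolution for every $\delta'\ge\delta$. If $\Delta h+(V-E)h=0$ with $E\ge\Lambda-c_0\delta^2$, then $|h|$ is a $\delta$-subsolution. If in addition $h$ vanishes on the boundary of a ball, the same is true of the extension of $|h|$ by zero outside that ball.

\begin{lemma}\label{lem:res}
Let $V$ be admissible and let $B$ be a ball of radius $R\ge1$. Suppose that $E>0$ and $\lambda(V,B)\le E-\eta$, where $0<\eta\le1$. If $\phi\ge0$ is Lipschitz in $\overline B$ and $\Delta\phi+(V-E)\phi\ge0$ in $B$, then
\[
\max_{\overline B}\phi\le CR^{d/2}\eta^{-1}\max_{\partial B}\phi.
\]
\end{lemma}

\begin{proof}
Since $\lambda(V,B)<E$, the operator $E-\Delta-V$ satisfies the maximum principle in $B$. Let $h\ge0$ solve $(E-\Delta-V)h=V$ in $B$ with $h=0$ on $\partial B$. Then $\|h\|_{L^2}\le CR^{d/2}/\eta$. The extension of $h$ by zero satisfies $\Delta h\ge-C(h+1)$, so the local bound for subsolutions gives $\|h\|_\infty\le CR^{d/2}/\eta$. Finally, $(E-\Delta-V)(1+h)=E>0$, and hence $\phi\le(1+h)\max_{\partial B}\phi$.
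\end{proof}

\subsection{Induction on scales}

Let $\gamma_0=3/2$ and $\gamma_{j+1}=\gamma_j(1-8/\ell_j)$. If $\ell_0$ is large, then $\gamma_j\ge1$ for all $j$.

\begin{prop}\label{prop:msa}
If $\ell_0$ is large enough, the following statements hold for all $j\ge0$.
\begin{enumerate}
\item[$(\mathrm A_j)$] Let $\delta\in[\delta_j,\delta_{j-1}]$ if $j\ge1$, and $\delta=1$ if $j=0$. Suppose that an admissible $V$ has no $\delta$-well in $B(y,\ell_j+1)$, and that $\phi$ is a $\delta$-subsolution in $B(y,\ell_j)$. Then
\[
\phi(y)\le e^{-\gamma_j\ell_j}\max_{\overline B(y,\ell_j)}\phi.
\]
\item[$(\mathrm B_j)$] If $|\sigma|\le\delta_j$, then $\lambda(V_\sigma,B_{5\ell_j})\le\Lambda-2c_0|\sigma|^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W_\sigma=V_\sigma-\alpha(\sigma)U$ be the admissible potential with the term $k=0$ removed. For $E>\lambda(W_\sigma,B_{5\ell_j})$, let $G_j(\sigma,E)$ be the inverse of $E-\Delta-W_\sigma$ in $B_{5\ell_j}$ with Dirichlet conditions, and set
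\[
\cK_j(\sigma,E)=\sqrt U\,G_j(\sigma,E)\sqrt U.
\]
This is a nonnegative self-adjoint operator on $L^2(B_1)$. The Birman--Schwinger principle states that
\begin{equation}\label{BS}
\lambda(V_\sigma,B_{5\ell_j})\le E\quad\Longleftrightarrow\quad\alpha(\sigma)\|\cK_j(\sigma,E)\|\le1.
\end{equation}
In particular $\|\cK_j(0,\Lambda)\|\le1$ whenever this operator is defined. Since $\alpha(\sigma)\le1-|\sigma|^2$, statement $(\mathrm B_j)$ will follow once we show that $\cK_j$ is defined at the relevant points and that
\begin{equation}\label{goal}
\|\cK_j(\sigma,\Lambda-2c_0|\sigma|^2)\|\le1+|\sigma|^2\quad\text{for }|\sigma|\le\delta_j.
\end{equation}

\smallskip
\emph{Step 1: the initial scale.} In $(\mathrm A_0)$ the potential vanishes in $B(y,\ell_0)$, so $\Delta\phi\ge4\phi$. Compare $\phi$ with a multiple of the average of $e^{2\omega\cdot(x-y)}$ over unit vectors $\omega$. This average equals $1$ at $y$ and exceeds $e^{3\ell_0/2}$ on $\partial B(y,\ell_0)$, which proves $(\mathrm A_0)$.

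By \eqref{sep}, $W_\sigma=0$ in $B_{5\ell_0}$ for $|\sigma|\le1$. So $\cK_0=\cK_0(E)$ does not depend on $\sigma$, and $\|\partial_E\cK_0\|\le\|U\|_\infty$ for $E\ge4$. This gives \eqref{goal} for $j=0$.

We record one more fact about $\cK_0$. In the sense of quadratic forms, $\cK_0(\Lambda)\le\sqrt U(5-\Delta)^{-1}\sqrt U$, where the resolvent is taken in $\R^d$. The operator on the right is compact and has norm one. Its top eigenvalue is simple with an even eigenfunction, because the ground state of $\Delta+U$ is simple and even. Hence there is $\kappa>0$, depending only on $U$, such that
\begin{equation}\label{odd}
\langle f,\cK_0(\Lambda)f\rangle\le(1-2\kappa)\|f\|^2\quad\text{for all odd }f.
\end{equation}

\smallskip
\emph{Step 2: $(\mathrm A_j)$ and $(\mathrm B_j)$ imply $(\mathrm A_{j+1})$.} Write $\ell=\ell_j$ and let $\delta\in[\delta_{j+1},\delta_j]$. Suppose that $V$ has no $\delta$-well in $B(y,\ell^2+1)$, and let $\phi$ be a $\delta$-subsolution in $B(y,\ell^2)$. Let $\Phi(t)=\max_{\overline B(y,t)}\phi$. We claim that
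\begin{equation}\label{step}
\Phi(t)\le e^{-\gamma_j\ell}\,\Phi(t+\ell)
\end{equation}
for all but at most eight of the values $t=0,\ell,\dots,\ell^2-\ell$. Since $\Phi$ is nondecreasing, this gives $\phi(y)\le e^{-\gamma_j\ell(\ell-8)}\Phi(\ell^2)$, which is $(\mathrm A_{j+1})$.

The ball $B(y,\ell^2+1)$ contains at most one $\delta_j$-well. If it contains none, \eqref{step} follows from $(\mathrm A_j)$ for every $t$. If it contains one, call it $z$. Then $(\mathrm A_j)$ still gives \eqref{step} for $t\le|z-y|-\ell-1$.

Now let $t\ge|z-y|+6\ell$, and assume as we may that $\Phi(t)>0$. Since $z$ is not a $\delta$-well, $V(z+\cdot)\le V_{\sigma'}$ for some $\sigma'$ with $\delta\le|\sigma'|<\delta_j$. By $(\mathrm B_j)$, $\lambda(V,B(z,5\ell))\le\Lambda-2c_0\delta^2$. Apply Lemma \ref{lem:res} with $E=\Lambda-c_0\delta^2$, and then $(\mathrm A_j)$ at the points of $\partial B(z,5\ell)$. As $\delta^{-2}\le\ell^{4q}$, we obtain
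\[
\max_{\overline B(z,5\ell)}\phi\le C\ell^{d/2+4q}e^{-\ell}\max_{\overline B(z,6\ell)}\phi\le\frac12\Phi(t).
\]
So the maximum $\Phi(t)$ is attained outside $B(z,5\ell)$. Statement $(\mathrm A_j)$ applies at the maximum point and gives \eqref{step}. The remaining values of $t$ lie in an interval of length $7\ell+1$, and the claim is proved.

\smallskip
\emph{Step 3: comparison of $\cK_{j+1}$ with $\cK_j$.} Assume $(\mathrm A_j)$ and let $|\sigma|\le\delta_j$. By \eqref{sep}, $W_\sigma$ has no $\delta_j$-well in $B_{\ell_j^3}$. It follows that
\begin{equation}\label{gap}
\lambda(W_\sigma,B_{5\ell_j})\le\lambda(W_\sigma,B_{5\ell_{j+1}})<\Lambda-c_0\delta_j^2.
\end{equation}
Indeed, otherwise the positive eigenfunction in $B_{5\ell_{j+1}}$, extended by zero, would be a $\delta_j$-subsolution that violates $(\mathrm A_j)$ at its maximum point. Let
\[
O_j=\big\{(\sigma,E):|\sigma|\le\delta_j,\ |E-\Lambda|\le c_0\delta_j^2/2\big\}.
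\]
On $O_j$, the operators $G_j$ and $G_{j+1}$ have norm at most $C\delta_j^{-2}\le C\ell_j^{2q}$. By the resolvent identity, the third derivatives of $\cK_j$ and $\cK_{j+1}$ in $(\sigma,E)$ are bounded there by $C\ell_j^{8q}$.

Let $(\sigma,E)\in O_j$, $\|f\|_{L^2}\le1$ and $h=G_{j+1}(\sqrt Uf)$. Outside $B_1$ the function $h$ solves the homogeneous equation. Interior estimates give $|h|\le C\ell_j^{2q}$ for $4\ell_j\le|x|\le6\ell_j$, and $(\mathrm A_j)$ then gives $|h|\le C\ell_j^{2q}e^{-\ell_j}$ on $\partial B_{5\ell_j}$. The function $h-G_j(\sqrt Uf)$ solves the homogeneous equation in $B_{5\ell_j}$ and equals $h$ on the boundary. By \eqref{gap} and Lemma \ref{lem:res},
\[
\|\cK_{j+1}-\cK_j\|\le C\ell_j^{d/2+4q}e^{-\ell_j}\quad\text{on }O_j.
\]

We interpolate between this bound and the bound on third derivatives. Let
\[
O_j'=\big\{(\sigma,E):|\sigma|\le\delta_{j+1},\ \Lambda-2c_0\delta_{j+1}^2\le E\le\Lambda\big\},\qquad\tau=\ell_j^{-9q}.
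\]
The $\tau$-neighborhood of $O_j'$ is contained in $O_j$. By Taylor's formula with increments $\pm\tau$, the function $\cK_{j+1}-\cK_j$ and its first and second derivatives in any unit direction are bounded on $O_j'$ by
\begin{equation}\label{C2}
C\tau^{-2}\ell_j^{d/2+4q}e^{-\ell_j}+C\tau\ell_j^{8q}\le\ell_j^{-1},
\end{equation}
provided $\ell_0$ is large.

\smallskip
\emph{Step 4: $(\mathrm A_0),\dots,(\mathrm A_j)$ imply $(\mathrm B_{j+1})$.} Write $\cK=\cK_{j+1}$. The sets $O_i'$ decrease with $i$. Summing \eqref{C2}, we see that $\cK-\cK_0$ and its first and second directional derivatives are bounded by $2/\ell_0$ on $O_j'$. Let $|\sigma|\le\delta_{j+1}$, $E=\Lambda-2c_0|\sigma|^2$ and $\cK'=\sigma\cdot\partial_\sigma\cK(0,\Lambda)$. Since $\cK_0$ does not depend on $\sigma$, we have $\|\cK'\|\le2|\sigma|/\ell_0$ and
\begin{equation}\label{taylor}
\|\cK(\sigma,E)-\cK(0,\Lambda)-\cK'\|\le\Big(2c_0(\|U\|_\infty+1)+\frac1{\ell_0}\Big)|\sigma|^2=\Big(\frac12+\frac1{\ell_0}\Big)|\sigma|^2.
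\end{equation}

The reflection $x\mapsto-x$ conjugates $\cK(\sigma,\Lambda)$ to $\cK(-\sigma,\Lambda)$. Therefore $\cK(0,\Lambda)$ preserves parity, while $\cK'$ exchanges even and odd functions. Write $f=f_e+f_o$ with $f_e$ even and $f_o$ odd. By $\|\cK(0,\Lambda)\|\le1$ and \eqref{odd}, if $2/\ell_0\le\kappa$ then
\begin{align*}
\langle f,(\cK(0,\Lambda)+\cK')f\rangle&\le\|f_e\|^2+(1-\kappa)\|f_o\|^2+2\|\cK'\|\,\|f_e\|\,\|f_o\|\\
&\le\big(1+\kappa^{-1}\|\cK'\|^2\big)\|f\|^2.
\end{align*}
Together with \eqref{taylor}, this gives $\|\cK(\sigma,E)\|\le1+(\frac12+C/\ell_0)|\sigma|^2$. Hence \eqref{goal} holds at level $j+1$ when $\ell_0$ is large.

Steps 1, 2 and 4 close the induction. All the requirements on $\ell_0$ are independent of $j$.
\end{proof}

\section{Optimality of the rate}\label{sec:opt}

We fix $\ell_0$ as in Proposition \ref{prop:msa}, and with it the potential $\cV$. Constants may now depend on $\ell_0$.

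\begin{proof}[Proof of Theorem \ref{thm3}]
For $g=0$ we have $u_0=-t\Hb(0)$. Put $T=1/\eps$ and
\[
\eta(T)=\sup_{x\in\R^d,\ 0\le t\le T}\big|S_t^\theta0(x)+t\Hb(0)\big|,
\]
so that the left-hand side of \eqref{lower} equals $\eps\eta(T)$. The quantity $\eta(T)$ does not depend on $\theta$. This follows from \eqref{cov}, the density of $M\R^d$ in $\T^N$, and continuity in the phase.

For $\sigma\in\Pi$, the function $Z=\exp(-S_t^{r\sigma}0)$ solves
\[
\partial_tZ=\Delta Z+V_\sigma Z,\qquad Z(\cdot,0)=1.
\]
Take $\sigma=0$ and compare $Z$ with the Dirichlet ground state of a ball $B$. This gives $\Hb(0)\ge\lambda(V_0,B)$ for every $B$, and hence
\begin{equation}\label{HL}
\Hb(0)\ge\Lambda.
\end{equation}

Let $R$ be large and $\delta=\rho(R)$. Choose $j\ge1$ with $\delta\in[\delta_{j+1},\delta_j]$, and let $\ell=\ell_{j+1}$. By Lemma \ref{lem:rho}(ii) and the inequality $q\ge4d$,
\[
\ell=\delta_j^{-2/q}\le\delta^{-2/q}\le CR^{1/2}.
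\]
Let $My+r\sigma$ be a point at which the maximum in \eqref{rho} is attained. Then $V_\sigma$ has no $\delta$-well in $B(y,R)$. Indeed, such a well $x_k$ would satisfy
\[
\big|(My+r\sigma)+M(x_k-y)-k\big|=r|\sigma-s_k|<\rho(R).
\]

Let $B=B(y,R/2)$. Arguing as for \eqref{gap}, we deduce from $(\mathrm A_{j+1})$ that $\lambda(V_\sigma,B)<\Lambda-c_0\delta^2$. Put $E=\Lambda-c_0\delta^2/2$, and let $w\ge0$ solve
\[
\Delta w+(V_\sigma-E)w=0\ \text{ in }B,\qquad w=1\ \text{ on }\partial B.
\]
Lemma \ref{lem:res} gives $\max w\le CR^{d/2}\delta^{-2}\le R^C$. Applying $(\mathrm A_{j+1})$ successively $\lfloor R/(2\ell)\rfloor$ times, we obtain
\begin{equation}\label{wsmall}
w(y)\le R^Ce^{-(R/2-\ell)}\le e^{-R/4}.
\end{equation}
On the other hand $\Delta w\le\Lambda w$. Comparison with $\exp(-\sqrt\Lambda(x_1-y_1+R/2))$ shows that $w\ge e^{-\sqrt\Lambda R}$ in $B$.

Write $\eta=\eta(T)$ and consider
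\[
\overline Z(x,t)=\Big(e^{\eta+t\Hb(0)}+e^{\sqrt\Lambda R+Et}\Big)w(x).
\]
Since $\Hb(0)\ge E$ by \eqref{HL}, $\overline Z$ is a supersolution of the equation for $Z$ in $B\times(0,T]$. It dominates $Z$ at $t=0$ by the lower bound on $w$, and on $\partial B\times[0,T]$ by the definition of $\eta$. Hence $Z(y,T)\le\overline Z(y,T)$. By \eqref{HL} and \eqref{wsmall},
\[
e^{-\eta}\le e^{-T\Hb(0)}Z(y,T)\le e^{-R/4}\Big(e^{\eta}+e^{\sqrt\Lambda R-c_0\rho(R)^2T/2}\Big).
\]
Now choose $R$ as the solution of $c_0\rho(R)^2T=2\sqrt\Lambda R$. This is possible because $\rho$ is continuous, positive and nonincreasing, and $R\to\infty$ as $T\to\infty$. Then $e^{-\eta}\le2e^{\eta-R/4}$, and for large $T$
\[
\eta(T)\ge R/10\ge c\big\{R+T\rho(R)^2\big\}.
\]
This is the first inequality in \eqref{lower}. The second follows from Lemma \ref{lem:rho}(ii).

In the situation of (ii), there are infinitely many $k$ with $|M^Tk|\le|k|^{-\nu_1}$. For such $k$ let $R=1/(4|M^Tk|)$ and $\eps=R^{-1-2/\nu_1}$. Lemma \ref{lem:rho}(iii) gives $\rho(R)\ge cR^{-1/\nu_1}$. Since $\rho$ is nonincreasing, the infimum in \eqref{lower} is at least
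\[
\min\{\eps R,\rho(R)^2\}\ge c\,\eps^{2/(\nu_1+2)}.
\]

Finally, suppose that $\chi$ is a bounded solution of the cell problem with constant $h$. Then $e^{ht-\chi}$ solves the same linear equation as $\exp(-S_t^\theta0)$, and comparison gives $|S_t^\theta0+ht|\le2\|\chi\|_\infty$. So $h=\Hb(0)$ and $\eta$ is bounded. This contradicts \eqref{lower} and proves (iii).
\end{proof}

\begin{remark}\label{rem:heat}
For the operator $\partial_t-\Delta-\cV$, estimate \eqref{heat} cannot hold for all $K$ with an exponent $a'>0$ smaller than $\nu(M)/(\nu(M)+2)$. Indeed, $\Gamma$ is at most $e^{Ct}$ times the free heat kernel, so $\int_{|x-y|>Kt}\Gamma(t,x,y)\,dy\le1$ for large $K$. Since $\min\Lb=-\Hb(0)<0$, integrating \eqref{heat} in $y$ would give $\eta(T)\le CT^{a'}$. This contradicts Theorem \ref{thm3}(ii).
\end{remark}

\end{document}
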